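\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
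\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}

\begin{document}
\title{Rational equivalence of CM points on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a connected Shimura variety of type $\SO(N,2)$ over a totally real field $F\ne\Q$. For $N\ge3$, a conjecture of Beilinson and Bloch predicts that any two algebraic points of $X$ are rationally equivalent. When $N\ge 11$, we prove this for the small CM points, with no restriction on their CM fields or conductors or on the level. These points are dense in $X(\CC)$, and every top degree intersection of special cycles is a multiple of their common class. The proof shows that, on unitary Shimura subvarieties, the modularity of Kudla's generating series forces most of the series to vanish. Additionally, we obtain a canonical zero-cycle of Beauville--Voisin type on the corresponding ball quotients in every dimension at least two.
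\end{abstract}

\section{Introduction}

Let $F\neq\Q$ be a totally real field with a fixed real place $\tau$. Let $V$ be a quadratic space over $F$ which has signature $(N,2)$ at $\tau$ and is positive definite at the other real places. Set
\[ \cD=\{[z]\in\PP(V\otimes_{F,\tau}\CC)\mid (z,z)=0,\ (z,\bar z)<0\}, \]
and let $\cD^+$ be one of its two components. For a neat congruence subgroup $\Gamma\le \SO(V)(F)$ preserving $\cD^+$, the quotient $X=\Gamma\backslash\cD^+$ is a smooth projective variety of dimension $N$ with a canonical model over $\overline\Q$. We write $\ell$ for the first Chern class of its tautological line bundle.

Beilinson and Bloch conjecture that the Albanese map is injective on degree zero $0$-cycles of any smooth projective variety over $\overline\Q$ \cite{Bei87,Blo84}. If $N\ge3$, then $\Gamma$ has property (T) and so the Albanese variety of $X$ is trivial. Any two algebraic points of $X$ should therefore be rationally equivalent. There is no apparent geometric reason for this. The variety $X$ has ample canonical bundle and contains no rational or elliptic curves. For small $\Gamma$ it carries non-zero holomorphic $N$-forms, so the same statement for complex points is false \cite{Mum68}.

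The simplest algebraic points of $X$ are the \emph{small CM points}. These are the images of the $[z]\in\cD^+$ for which the negative plane spanned by the real and imaginary parts of $z$ is defined over $F$. Equivalently, $[z]$ is defined over a CM quadratic extension $E\subset\CC$ of $\tau(F)$, in which case we call it an \emph{$E$-point}. For example, if $N=1$, then $X$ is a Shimura curve and these are its CM points, whose differences give the Heegner points on its Jacobian. Our main result is that the conjecture holds for small CM points in large dimension.

\begin{theorem}\label{intromain}
Suppose that $N\ge11$. Then all small CM points of $X$ have the same class $o_X$ in the integral Chow group $\CH_0(X)$, and $\ell^N=\deg(\ell^N)\,o_X$. In particular, a single rational equivalence class of points is dense in $X(\CC)$ for the Euclidean topology.
\end{theorem}

This is proved in Section \ref{sec:final}. As a consequence, the ring generated by $\ell$ and the special cycles of $X$ is one dimensional in codimension $N$ (Corollary \ref{ring}). It also follows that a degree zero Heegner divisor on a special curve of $X$ is rationally trivial on $X$, even if it has infinite order on the curve.

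The class $o_X$ is analogous to the canonical class of Beauville and Voisin on a K3 surface \cite{BV04}, and dense classes of points on general K3 surfaces were found by Maclean \cite{Mac04}. Both arguments rely on rational or elliptic curves. On abelian surfaces, Gazaki and Love obtain relations predicted by the conjecture from hyperelliptic curves \cite{GL23}. For Shimura varieties, Qiu has shown that the Faber--Pandharipande cycle on the square of a Shimura curve vanishes \cite{Qiu24}. Kudla has described the ring of special cycles modulo the radical of its intersection pairing \cite{Kud20}. Bruinier, Rosu and Zemel point out, in the non-compact case, that the conjecture predicts the vanishing of degree zero special $0$-cycles \cite{BRZ24}. Special $0$-cycles are certain weighted sums of small CM points. As far as we know, it was not previously known that the individual points span a finite dimensional subspace of $\CH_0(X)_\Q$.

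Most of the proof takes place on the unitary Shimura subvarieties of $X$, which are ball quotients. The first step is a result about these which holds in every dimension at least two.

\begin{theorem}\label{introball}
Let $S$ be a connected Shimura variety attached to a Hermitian space over a CM extension of $F$ which has signature $(n,1)$ at $\tau$ and is definite elsewhere, with $n\ge2$. For every special subvariety $Y\subseteq S$ of dimension $k\ge1$, the class $\ell^k\cdot[Y]$ is proportional to $\ell^n$ in $\CH_0(S)_\Q$.
\end{theorem}

Here special subvarieties are those defined by Hermitian subspaces, see Definition \ref{special} and Corollary \ref{canonical}.

The method is as follows. The generating series of special $0$-cycles on $S$ is an automorphic form on $\Un(n,n)$. At every place it transforms like a theta series, but the local Hermitian spaces involved do not come from a global one, i.e.\ they are incoherent in the sense of Kudla \cite{Kud97b}. We show that very few automorphic forms can behave in this way. In Section \ref{sec:canonical}, we rule out an Eisenstein contribution for $n=2$, which gives Theorem \ref{introball}. In Section \ref{sec:fourfolds}, we show that for $n=4$ only one shape of Arthur parameter can occur in the cuspidal part. Here we pass from a large Arthur $\SL_2$ to a pole of an $L$-function and then to a theta lift, as Bergeron, Millson and M\oe glin do in their work on cohomology \cite{BMM16}. In Section \ref{sec:orthogonal}, an argument using Howe's notion of rank \cite{How82} shows that the remaining contribution dies in $X$.

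Two of the inputs are recent. The convergence of the generating series is taken from a preprint of Raum \cite{Rau26}. We also use Mok's endoscopic classification \cite{Mok15}, whose outstanding prerequisites are supplied by the preprints \cite{AGI24,HD26}. We do not prove the conjecture for all algebraic points of $X$, nor do we treat CM points whose CM field has degree greater than two over $F$.

\section{Special cycles on ball quotients}\label{sec:cycles}

We begin by recalling Kudla's generating series.

\begin{notation}
We write $\A$ and $\A_f$ for the ad\`eles and finite ad\`eles of $F$. Varieties are over $\CC$, all levels are neat, and Chow groups have complex coefficients unless stated otherwise. Until the end of Section \ref{sec:orthogonal}, we fix a CM quadratic extension $E/F$, with quadratic character $\varepsilon$, and an embedding $E\subset \CC$ extending $\tau$.

A Hermitian space $W$ over $E$ of dimension $m=n+1$ is \emph{of ball type} if it has signature $(n,1)$ at $\tau$ and is positive definite at the other real places. Since $F\ne\Q$, such a space is anisotropic. Let $\cB_W$ be the ball of negative lines in $W\otimes_E\CC$. For an open compact $K\le \Un(W)(\A_f)$, set
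\[ S_K=S_K(W)=\Un(W)(F)\backslash\bigl(\cB_W\times \Un(W)(\A_f)/K\bigr). \]
This is smooth and projective of dimension $n$, and its tautological class $\ell$ is ample. The determinant identifies $\pi_0(S_K)$ with $\Un(1)(F)\backslash\Un(1)(\A_f)/\det K$.
\end{notation}

\begin{definition}\label{special}
Let $U\subset W$ be a totally positive definite subspace, possibly zero, and let $h\in\Un(W)(\A_f)$. Set $K_h=\Un(U^\perp)(\A_f)\cap hKh^{-1}$. The cycle $Z(U,h)$ is the pushforward of the fundamental class under
\begin{equation}\label{specialmap}
S_{K_h}(U^\perp)\to S_K(W),\qquad [z,h']\mapsto[z,h'h].
\end{equation}
A \emph{special subvariety} is the image of a connected component under such a map. If $Y$ is special of dimension $k$, we set
\[ o(Y)=\frac{\ell^k\cdot[Y]}{\deg(\ell^k\cdot[Y])}\in\CH_0(S_K). \]
These classes are compatible with pushforward under \eqref{specialmap} and under change of level.
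\end{definition}

The components of $Z(U,h)$ can be separated by shrinking the level.

\begin{lemma}\label{isolate}
Let $K'=\{k\in K\mid\det k\in\det K_h\}$. Then at level $K'$ the map \eqref{specialmap} has the same source as at level $K$ and is bijective on $\pi_0$.
\end{lemma}
\begin{proof}
The group $K'$ is open and contains $h^{-1}K_hh$. Hence $K'_h=K_h$ and $\det K'=\det K_h$.
\end{proof}

\begin{construction}[{\cite{Kud97a}, \cite[Sec.\ 3]{Liu11}}]\label{series}
Let $G_r=\Un(r,r)$ be the quasi-split unitary group. Fix the standard additive character $\psi$ of $\A/F$ and a unitary Hecke character $\chi$ of $E$ with $\chi|_{\A^\times}=\varepsilon^m$. These define a Weil representation $\omega$ of $G_r(\A)$ on $\cS(W(\A)^r)$. The Siegel Levi acts by
\[ (\omega(\mathbf m(a))\phi)(x)=\chi(\det a)\,|\det a|_E^{m/2}\,\phi(xa), \]
and the Siegel unipotent acts through the character $\psi_{T(x)}$ attached to the Gram matrix $T(x)$.

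Suppose that $x\in W(\A_f)^r$ has the form $h^{-1}x_0$, where the entries of $x_0\in W^r$ span a totally positive definite subspace $U$. Then set $Z(x)=(-\ell)^{r-\dim U}\cdot Z(U,h)$. For all other $x$, set $Z(x)=0$. Given a Hermitian matrix $T$ over $E$ and $\phi\in\cS(W(\A_f)^r)^K$, define
\[ Z(T,\phi)=\sum_{x\in K\backslash\Omega_T}\phi(x)Z(x)\in\CH^r(S_K),\qquad \Omega_T=\{x\in W(\A_f)^r\mid T(x)=T\}. \]
The map $\phi\mapsto Z(T,\phi)$ is equivariant for the Hecke algebra of $\Un(W)$. If $T$ is non-singular, then each $K$-orbit in $\Omega_T$ is open and compact in $\Omega_T$, so its characteristic function is the restriction of some $\phi$.

Let $\varphi_0$ be the Gaussian on $r$ copies of the totally positive definite space of dimension $m$ over $E\otimes_\Q\R$. For $T\ge0$, set $\cW_T(g_\infty)=(\omega(g_\infty)\varphi_0)(y)$, where $y$ is any $r$-tuple with Gram matrix $T$. The \emph{generating series} is
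\[ \Theta_r(g,\phi)=\sum_{T\ge0}Z(T,\omega(g_f)\phi)\,\cW_T(g_\infty),\qquad g\in G_r(\A). \]
By a \emph{holomorphic form} we mean an automorphic form on $G_r$ which transforms under the archimedean maximal compact subgroup as $\varphi_0$ does and which, like $\varphi_0$, is killed by the lowering operators.
\end{construction}

\begin{theorem}[Liu, Raum]\label{modularity}
For $1\le r\le n$ and any linear functional $\lambda$ on $\CH^r(S_K)$, the series $\lambda(\Theta_r(g,\phi))$ converges absolutely to a holomorphic form.
\end{theorem}
\begin{proof}
Liu proves this for $r=1$, and for all $r$ subject to absolute convergence \cite[Thm.\ 3.5]{Liu11}. Convergence may be checked on each component of $S_K$, where it follows from \cite[Thm.\ A]{Rau26}.
\end{proof}

\begin{lemma}\label{hodgeclass}
If $Y$ is a special subvariety of positive dimension, then $o(Y)$ is a linear combination of the classes $o(C)$ for special curves $C\subseteq Y$.
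\end{lemma}
\begin{proof}
Let $\lambda$ be a functional on $\CH^1(S_K)$ which kills all special divisors, and take $\phi$ with $\phi(0)\ne0$. Then $\lambda(\Theta_1(g,\phi))$ gives a Hilbert modular form of positive weight with constant $q$-expansion, so $\lambda(\ell)=0$. Thus $\ell$ is a linear combination of special divisors. Apply this to the Shimura variety defining $Y$ and use induction on $\dim Y$.
\end{proof}

\section{Automorphic preliminaries}\label{sec:automorphic}

\begin{notation}
Let $v$ be a place of $F$ and $W'$ a Hermitian space over $E\otimes_FF_v$. We say that an irreducible representation of $G_r(F_v)$ \emph{comes from $W'$} if it is a quotient of the Weil representation on $\cS(W'^r)$. This depends on the splitting character, which is $\chi$ unless stated otherwise. If $v$ is real, then a holomorphic vector in a unitary representation generates the same irreducible lowest weight representation as $\varphi_0$. This representation comes from the space of signature $(m,0)$.

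We write $\mu[b]$ for the character $\mu\circ\det$ of $\GL_b$ and $\times$ for normalised parabolic induction.
\end{notation}

\begin{theorem}\label{local}
Suppose that $m<2r$.
\begin{enumerate}[i)]
\item At any place, an irreducible representation of $G_r(F_v)$ comes from at most one Hermitian space of dimension $m$.
\item For almost all $v$ the following holds. If $\pi_v$ is unramified and comes from $W_v$, and $w$ is a place of $E$ above $v$, then the Satake parameter of the standard base change of $\pi_v$ at $w$ has $\chi_w(\varpi_w)q_w^{(2r-m-1)/2}$ as an eigenvalue.
\end{enumerate}
\end{theorem}
\begin{proof}
The first occurrence indices in two different Witt towers have sum at least $4r+2$ \cite[Thm.\ 1.10, Sec.\ 7]{SZ15}, which gives \emph{i)}. Part \emph{ii)} is the unramified theta correspondence, see \cite{MVW87} and, for split $v$, \cite{Min08}.
\end{proof}

\begin{theorem}[{\cite[Thm.\ 2.5.2]{Mok15}}]\label{mok}
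A cuspidal automorphic representation $\pi$ of $G_r(\A)$ has a parameter $\Psi=\boxplus_i\,\sigma_i[b_i]$, where the $\sigma_i$ are unitary conjugate self-dual cuspidal representations of $\GL_{n_i}(\A_E)$ and $\sum n_ib_i=2r$. It has the following properties.
\begin{enumerate}[i)]
\item For almost all $w$, the Satake eigenvalues of the base change of $\pi$ at $w$ are the numbers $\alpha q_w^{j}$, where $\alpha$ is an eigenvalue of some $\sigma_{i,w}$ and $j\in\{\frac{b_i-1}2,\frac{b_i-3}2,\dots,\frac{1-b_i}2\}$.
\item If $n_i=1$, then $\sigma_i|_{\A^\times}=\varepsilon^{b_i}$.
\item At every finite place $v=w\bar w$ split in $E$, the component $\pi_v$ is the representation of $\GL_{2r}(E_w)$ attached to $\Psi_w$. If all $n_i=1$, this is the product of the $\sigma_{i,w}[b_i]$ under $\times$.
\end{enumerate}
\end{theorem}

The next result goes back to work of Kudla--Rallis, M\oe glin and Ginzburg--Jiang--Soudry.

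\begin{theorem}[{\cite[Thm.\ B.4]{Liu21}}]\label{pole}
Let $\pi$ be a cuspidal automorphic representation of $G_r(\A)$, let $0<m'<2r$, and let $\mu$ be a unitary Hecke character of $E$ with $\mu|_{\A^\times}=\varepsilon^{m'}$. Suppose that the partial standard $L$-function $L^\Sigma(s,\pi\times\mu^{-1})$ has a pole at $s=(2r+1-m')/2$. Then $\pi$ has a non-zero theta lift to a global Hermitian space of dimension $m'$. In particular, there is a Hermitian space $W'$ over $E$ of dimension $m'$ such that every $\pi_v$ comes from $W'_v$, with splitting character $\mu$.
\end{theorem}

Finally, we need two local calculations.

\begin{definition}
Let $k$ be a $p$-adic field and $N_r\cong \mathrm M_r(k)$ the unipotent radical of the $(r,r)$-parabolic of $\GL_{2r}(k)$. A character $n\mapsto\psi(\tr\beta n)$ of $N_r$ is \emph{non-degenerate} if $\beta$ is invertible. Its stabiliser in the Levi is then a copy of $\GL_r(k)$.

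We call a representation of $\GL_4(k)$ \emph{minimal} if it is of the form $\mu[3]\times\mu'$ with $\mu,\mu'$ unitary characters. Such representations are irreducible and infinite dimensional. Their unitary twists and contragredients are again minimal.
\end{definition}

\begin{lemma}\label{jacquet}
\begin{enumerate}[i)]
\item Let $\eta$ be a character of $k^\times$ and $\rho$ a smooth representation of $\GL_4(k)$. The twisted Jacquet module of $\eta[4]\times\rho$ for a non-degenerate character of $N_4$ is isomorphic to $\eta[4]\otimes\rho$.
\item The twisted Jacquet module of a minimal representation for a non-degenerate character of $N_2$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $N_r=\Hom(k^{2r}/A,A)$ with $\dim A=r$. Both representations are spaces of sections of an equivariant sheaf on a Grassmannian. By \cite[Sec.\ 6]{BZ76}, a closed $N_r$-stable subset contributes nothing to the twisted Jacquet module if each of its points is fixed by a subgroup which acts trivially on the fibre and on which the character is non-trivial.

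For \emph{i)}, the stabiliser of a $4$-plane $Y\subset k^8$ acts on the fibre through its determinant on $Y$ and its action on $k^8/Y$. If $Y\cap A\ne0$, then $\Hom(k^8/A,Y\cap A)$ is a subgroup as above. The remaining $Y$ form a free $N_4$-orbit, which contributes a single fibre. The modulus characters are trivial on the diagonal $\GL_4(k)$, so this fibre is $\eta[4]\otimes\rho$.

For \emph{ii)}, the sheaf is a line bundle on $\PP^3(k)$. Given a point $y$, choose a line $l\subset k^4/A$ containing the image of $y$. Then $\Hom((k^4/A)/l,A)$ is a subgroup as above.
\end{proof}

\section{The canonical zero-cycle}\label{sec:canonical}

In this section, we prove Theorem \ref{introball}. Until Corollary \ref{canonical} we assume that $n=2$. Let $D\subset\CH^1(S_K)$ be the span of the $Z(x)$ for $x\in W(\A_f)$. It contains $\ell$, and it is also the span of the classes $Z(T,\phi)$ with $r=1$.

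\begin{lemma}\label{injects}
The cycle class map $D\to H^2(S_K,\CC)$ is injective.
\end{lemma}
\begin{proof}
Let $v$ be a split place at which $K$ is hyperspecial. Let $t_v$ be the spherical Hecke operator of $\Un(W)(F_v)\cong\GL_3(F_v)$ with Satake transform $\prod_{i=1}^3(1-\alpha_i)$. A partial Fourier transform identifies $L^2(W_v)$ with $L^2(\mathrm M_{3\times2}(F_v))$, which is unitarily induced from the representation $L^2(\GL_2(F_v))\boxtimes1$ of the $(2,1)$-parabolic. So $t_v$ kills $\cS(W_v)^{K_v}$ and hence kills $D$.

The kernel of the cycle class map on $D$ is a Hecke stable subspace of $\Pic^0(S_K)\otimes\CC$. On this, the spherical Hecke algebra acts through $\End(\Pic^0(S_K))\otimes\CC$. If the kernel is non-zero, it therefore contains an eigenvector whose eigenvalues occur in $H^1(S_K,\CC)$. By Rogawski's description of $H^1$ \cite[Secs.\ 13.3, 14.6, 15.3]{Rog90}, the corresponding Satake parameters at almost all split places are
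\[ \bigl(\eta_w(\varpi_w)q_w^{1/2},\ \eta_w(\varpi_w)q_w^{-1/2},\ \eta'_w(\varpi_w)\bigr). \]
Here $\eta,\eta'$ are unitary Hecke characters of $E$, and $\eta'$ is $(z/\bar z)^{\pm1}$ at the place above $\tau$. As all $t_v$ act by zero, we have $\eta'_w(\varpi_w)=1$ for almost all split $w$. This forces $\eta'=1$, which is a contradiction.
\end{proof}

\begin{notation}
Let $Q\subset G_2$ be the stabiliser of an isotropic line. Its Levi is $\Res_{E/F}\GL_1\times G_1$ and its modulus character is $|a|_E^3$. We choose the line so that the restriction map $\Phi\mapsto\Phi(-,0)$ on $\cS(W(\A)^2)$ is invariant under the unipotent radical of $Q$, is equivariant for $G_1$, and transforms under $a\in\A_E^\times$ by $\chi(a)|a|_E^{3/2}$.

Let $\pi$ be an irreducible space of cusp forms on $G_1$ and set $I=\Ind_{Q(\A)}^{G_2(\A)}(\chi\boxtimes\pi)$. Let $M(s)$ be the global intertwining operator attached to $\chi|\cdot|_E^s\boxtimes\pi$. It satisfies $M(s)M(-s)=1$ and is holomorphic at $s=0$ \cite[IV.1.10, IV.1.11]{MW95}. Since $\chi(\bar a)^{-1}=\chi(a)$, the operator $M(0)$ is an automorphism of $I$.

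Suppose that $A$ is an automorphic form on $G_2$ whose constant term along $Q$ satisfies
\begin{equation}\label{exponent}
A_Q(ag)=\chi(a)|a|_E^{3/2}A_Q(g),\qquad a\in\A_E^\times.
\end{equation}
We define $A_\pi\in I$ by letting $A_\pi(g)$ be the orthogonal projection to $\pi$ of the function $g_1\mapsto A_Q(g_1g)$.
\end{notation}

\begin{lemma}\label{fixed}
If $A$ satisfies \eqref{exponent}, then $M(0)A_\pi=A_\pi$.
\end{lemma}
\begin{proof}
Every automorphic form is a finite sum of Laurent coefficients of cuspidal Eisenstein series \cite[Thm.\ 14, Cor.\ 1]{Fra98}. Choose an orthogonal decomposition of the cusp forms on $G_1$ which includes $\pi$. The only terms which contribute to $A_\pi$ are then the coefficients at $s=0$ of the series induced from $\chi|\cdot|_E^s\boxtimes\pi$. Their sum is $\CT\, \mathrm{Eis}(s,f(s))$, where $f$ is a Laurent polynomial with values in the space of flat sections and $\CT$ denotes the coefficient of $s^0$.

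Set $f'(s)=f(s)+M(-s)f(-s)$. The functional equation gives $M(s)f'(s)=f'(-s)$. Writing $|a(g)|$ for the Iwasawa height, the formula for the constant term gives
\[ A_\pi=\CT\bigl(f(s)|a(g)|^{s}+M(s)f(s)|a(g)|^{-s}\bigr)=\CT\bigl(f'(s)|a(g)|^s\bigr). \]
A pole of $f'$ at $0$ would produce a positive power of $\log|a(g)|$, which \eqref{exponent} excludes. So $f'$ is holomorphic at $0$, and $A_\pi=f'(0)$ is fixed by $M(0)$.
\end{proof}

\begin{proposition}\label{surface}
In $\CH_0(S_K)$ we have $\ell\cdot D=\CC\,\ell^2$.
\end{proposition}
\begin{proof}
The strategy is to construct two automorphic forms whose constant terms differ only at $\tau$, and to show that they cannot both satisfy Lemma \ref{fixed}.

Suppose that $\lambda$ is a functional on $\CH_0(S_K)$ which kills $\ell^2$ but not $\ell\cdot D$. For some $\phi'$, the holomorphic form $\lambda(-\ell\cdot\Theta_1(g,\phi'))$ is then non-zero. It is cuspidal as $\lambda(\ell^2)=0$. Choose $\pi$ not orthogonal to it, so that $\pi_\tau$ is a discrete series representation of weight $3$. Let $\phi=\phi'\otimes\phi''$, where $\phi''$ is $K$-invariant and $\phi''(0)=1$.

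The first form is $A(g)=\lambda(\Theta_2(g,\phi))$. For the second, Lemma \ref{injects} provides a harmonic $(1,1)$-form $\xi$ on $S_K$ such that $\int_Z\xi=\lambda(-\ell\cdot Z)$ for all $Z\in D$. Let $\varphi_{\mathrm{KM}}$ be the product of the Kudla--Millson Schwartz form of type $(1,1)$ on $W_\tau$ with the Gaussians at the other real places. The theorem of Kudla and Millson \cite{KM90} states that the associated theta form satisfies
\begin{equation}\label{km}
\int_{S_K}\theta(g_1,\varphi_{\mathrm{KM}}\otimes\phi_1)\wedge\xi=\int_{\Theta_1(g_1,\phi_1)}\xi=\lambda(-\ell\cdot\Theta_1(g_1,\phi_1))
\end{equation}
for all $g_1\in G_1(\A)$ and $\phi_1\in\cS(W(\A_f))^K$. Let $\Phi$ be the product of $\varphi_{\mathrm{KM}}$ in the first variable, the Gaussian of the majorant in the second variable, and $\phi$. Set
\[ B(g)=\int_{S_K}\theta(g,\Phi)\wedge\xi,\qquad g\in G_2(\A). \]
This is a finite sum of theta lifts from the anisotropic group $\Un(W)$, and so is an automorphic form.

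Since $W$ is anisotropic, taking the constant term along $Q$ retains exactly the terms indexed by pairs $(x,0)$. Thus
\begin{align*}
A_Q(g)&=\sum_{x\in K\backslash W(\A_f)}(\omega(g_f)\phi)(x,0)\,\lambda(-\ell\cdot Z(x))\,\cW_{\mathrm{diag}(T(x),0)}(g_\infty),\\
B_Q(g)&=\int_{S_K}\sum_{x\in W}(\omega(g)\Phi)(x,0)\wedge\xi.
\end{align*}
Both satisfy \eqref{exponent}. They also agree whenever $g_\tau\in G_1(F_\tau)$. Indeed, at the other real places both are built from the same Gaussian, so the Iwasawa decomposition there reduces the claim to \eqref{km} with $\phi_1=(\omega(g_f)\phi)(-,0)$. Write $I=I_\tau\otimes I^\tau$ and let $\mathrm{ev}\colon I_\tau\to\pi_\tau$ be evaluation at the identity. We have shown that
\[ u:=(\mathrm{ev}\otimes1)A_\pi=(\mathrm{ev}\otimes1)B_\pi, \]
and $u\neq0$ by the choice of $\pi$.

The representation $I_\tau$ is unitary of finite length. Let $I^+$ and $I^-$ be the sums of its irreducible subrepresentations which come from the spaces of signature $(3,0)$ and $(2,1)$ respectively. As $A$ is holomorphic, $A_\pi\in I^+\otimes I^\tau$. As $B$ is a theta lift from $W$, we have $B_\pi\in I^-\otimes I^\tau$. So $I^+$ and $I^-$ are non-zero, and they have no common constituent by Theorem \ref{local} \emph{i)}.

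Since $I_\tau$ is induced from a discrete series representation of a maximal Levi, its commuting algebra is spanned by the identity and the normalised intertwining operator $R$. This is Harish-Chandra's completeness theorem \cite[Thm.\ 14.31]{Kna86}. It follows that $I_\tau=I^+\oplus I^-$ with both summands irreducible, and that $R$ acts on them by distinct scalars $c_+$ and $c_-$.

Now factorise $M(0)=R\otimes M'$. Applying Lemma \ref{fixed} to $A$ and to $B$, and then applying $\mathrm{ev}\otimes1$, we find that
\[ c_+(1\otimes M')u=u=c_-(1\otimes M')u. \]
This contradicts $u\ne0$.
\end{proof}

\begin{corollary}\label{canonical}
For any $n\ge2$, the class $o(Y)$ of a special subvariety $Y\subseteq S_K$ of positive dimension depends only on the component of $S_K$ containing $Y$.
\end{corollary}
\begin{proof}
First let $n=2$ and let $C$ be a special curve. By Lemma \ref{isolate}, we may shrink $K$ and assume that $C$ is the support of the part of some $Z(x)$ lying on one component $S^0$. Restricting Proposition \ref{surface} to $S^0$ gives $o(C)=o(S^0)$.

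In general, the special curves of a given component are the images of the discs $\cB_{W_1}$, where $W_1\subset W$ runs over the planes of ball type. If two such planes share a line of ball type, then their curves lie on a common special surface and so have the same class $o(C)$. Given any two planes, choose a line of ball type in each. A plane containing both lines links the two. So $o(C)$ depends only on the component. The general case now follows from Lemma \ref{hodgeclass} by comparing degrees.
\end{proof}

This proves Theorem \ref{introball}. For a component $c$ of $S_K$, we denote the common class by $o_c$. For a point $s\in c$, we also write $o_s=o_c$.

\section{CM points on unitary fourfolds}\label{sec:fourfolds}

In this section, $n=4$. We first determine which cusp forms can occur in $\Theta_4$.

\begin{proposition}\label{parameter}
Let $\pi$ be a cuspidal automorphic representation of $G_4(\A)$ containing a non-zero holomorphic form. Suppose that $\pi_v$ comes from $W_v$ for every finite $v$. Then the parameter of $\pi$ is $\eta[4]\boxplus\chi[3]\boxplus\eta'[1]$ for some unitary Hecke characters $\eta,\eta'$.
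\end{proposition}
\begin{proof}
Let $\Psi=\boxplus_i\,\sigma_i[b_i]$ be the parameter. By Theorem \ref{local} \emph{ii)}, for almost all $w$ we have $\chi_w(\varpi_w)q_w=\alpha q_w^j$ with $\alpha$ and $j$ as in Theorem \ref{mok} \emph{i)}. Since $q_w^{-1/2}<|\alpha|<q_w^{1/2}$ \cite{JS81}, we must have $j=1$. Hence $\alpha=\chi_w(\varpi_w)$, and the corresponding $b_i$ is odd and at least $3$.

Let $\sigma$ be the isobaric sum of all the $\sigma_i$ with $b_i$ odd and at least $3$. As $\sum n_ib_i=8$, it has rank one or two. It has $\chi_w(\varpi_w)$ as an eigenvalue for almost all $w$. By strong multiplicity one for isobaric representations \cite{JS81}, either $\sigma=\chi$ or $\sigma=\chi\boxplus\omega_\sigma\chi^{-1}$, where $\omega_\sigma$ is the central character. In both cases $\Psi$ has a summand $\chi[b']$ with $b'\ge3$ odd.

Let $b$ be the largest $b_i$. If $b=4$, then counting dimensions shows that $\Psi$ has the stated form. Otherwise $b\in\{3,5,7\}$, and $\Psi$ has a summand $\mu[b]$ with $\mu$ a character. If $b=3$ we take $\mu=\chi$. Consider
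\[ L^\Sigma(s,\pi\times\mu^{-1})=\prod_i\prod_jL^\Sigma(s+j,\sigma_i\otimes\mu^{-1}) \]
at $s=(b+1)/2$. Every factor is evaluated at a real point $\ge1$, so none vanishes \cite{JS76}, and one factor has the pole of the zeta function of $E$. By Theorem \ref{pole}, there is a global Hermitian space $W'$ of dimension $8-b$ from which every $\pi_v$ comes, with splitting character $\mu$.

If $b\ge5$, then $W'_v$ represents no non-singular $4\times4$ Hermitian matrix, so all non-singular Fourier coefficients vanish on $\pi$. This is impossible for a holomorphic cusp form. If $b=3$, then Theorem \ref{local} \emph{i)} shows that $W'_v\cong W_v$ for all finite $v$ and that $W'$ is totally positive definite. The discriminants of $W$ and $W'$ then differ only at $\tau$, which contradicts the product formula.
\end{proof}

\begin{notation}
Fix a line $P\subset W$ of ball type and let $z\in\cB_W$ be the corresponding point. Set $U=P^\perp$ and let $J=\Un(U)\subset\Un(W)$. This is a totally definite group which fixes $z$. At a split place $v$ we have $J(F_v)\cong\GL_4(F_v)$.
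\end{notation}

\begin{theorem}\label{fourfold}
Let $\lambda$ be a functional on $\CH_0(S_K)$ and let $v$ be any finite place split in $E$. Under right translation by $J(F_v)$, the function
\[ f_\lambda(u)=\lambda\bigl([z,u]-o_{[z,u]}\bigr),\qquad u\in J(\A_f), \]
generates a direct sum of minimal representations (possibly zero).
\end{theorem}
\begin{proof}
The groups $J$ and $\Un(P)$ commute, so the subgroup $K'$ of Lemma \ref{isolate} for $(U,u)$ does not depend on $u$. Replacing $K$ by $K'$, and $\lambda$ by its composite with pushforward, does not change $f_\lambda$. We may thus assume that $Z(U,u)$ has exactly one point on each component. Its point on the component $\det u$ is $[z,u]$.

For each component $c$, define a functional by $\lambda_c(Z)=\lambda(Z|_c-\deg(Z|_c)\,o_c)$. Then
\[ f_\lambda(u)=\sum_c\mathbf 1_c(\det u)\,\lambda_c(Z(U,u)). \]
The indicator functions $\mathbf 1_c$ are linear combinations of characters of finite order. So it suffices to prove the claim for the function $u\mapsto\lambda_c(Z(U,u))$.

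The functional $\lambda_c$ kills the canonical class of every component. By Corollary \ref{canonical}, it therefore kills $Z(T,\phi)$ for all singular $T$ and all $\phi$. Hence $\phi\mapsto\lambda_c(\Theta_4(-,\phi))$ is a $G_4(\A_f)$-equivariant map from $\cS(W(\A_f)^4)^K$ to holomorphic cusp forms.

Let $x_0\in W^4$ be a basis of $U$, with Gram matrix $T$. Choose $\phi$ restricting on $\Omega_T$ to the characteristic function of $Kx_0$, and set $A=\lambda_c(\Theta_4(-,\phi))$. For $u\in J(\A_f)$, define the matrix $a_u$ by $ux_0=x_0a_u$. If $x\in\Omega_T$, then $\phi(xa_u)\ne0$ exactly when $x\in Ku^{-1}x_0$. The $T$-th Fourier coefficient of $A$ thus satisfies
\begin{equation}\label{bessel}
A_T(\mathbf m(a_u))=\cW_T(1)\,\chi(\det a_u)\,\lambda_c(Z(U,u)),
\end{equation}
and $\cW_T(1)\ne0$.

Write $A$ as the finite sum of its non-zero projections to the members $\pi$ of an orthogonal decomposition of the cusp forms. Each such $\pi$ satisfies the hypotheses of Proposition \ref{parameter}. By Theorem \ref{mok} \emph{iii)}, we have $\pi_v\cong\eta_w[4]\times\rho$, where $\rho=\chi_w[3]\times\eta'_w$ is minimal. Consider the map which sends $A'\in\pi$ to the function $u\mapsto A'_T(\mathbf m(a_u))$. It is $J(F_v)$-equivariant. Since $\mathbf m(a_u)$ fixes $\psi_T$, it factors through the $\psi_T$-twisted Jacquet module at $v$. By Lemma \ref{jacquet} \emph{i)}, its image is a sum of minimal representations. The claim now follows from \eqref{bessel}.
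\end{proof}

\begin{remark}
We cannot expect $f_\lambda$ to vanish, because $S_K$ may have a non-trivial Albanese variety. The choice $n=4$ is the smallest for which the proof of Proposition \ref{parameter} applies. For smaller $n$, the analogue of $\sigma$ can have rank three, and an adjoint lift from $\GL_2$ has the eigenvalue $1$ at almost every place without containing the trivial character.
\end{remark}

\section{Passage to the orthogonal group}\label{sec:orthogonal}

We now return to the quadratic space $V$. For a neat open compact $K\le\SO(V)(\A_f)$, set $X_K=\SO(V)(F)\backslash(\cD\times\SO(V)(\A_f)/K)$.

\begin{construction}\label{embedding}
Let $W\subset V\otimes_FE$ be a totally isotropic subspace whose projectivisation contains an $E$-point of $\cD$. Equip it with the Hermitian form $(x,\bar y)$. Since $V$ is anisotropic, $W\cap\overline W=0$, and $W\oplus\overline W$ descends to a subspace of $V$. The signatures of this subspace are twice those of $W$, so $W$ is of ball type.

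Letting $\Un(W)$ act on $\overline W$ by conjugate matrices and trivially on $(W\oplus\overline W)^\perp$ gives an embedding $\Un(W)\subset\SO(V)$. Moreover $\cB_W=\cD\cap\PP(W\otimes_E\CC)$. For each $g\in\SO(V)(\A_f)$, we obtain a morphism
\[ \iota_g\colon S_{\Un(W)(\A_f)\cap gKg^{-1}}(W)\to X_K,\qquad[z,h]\mapsto[z,hg]. \]
\end{construction}

\begin{proposition}\label{dies}
Let $W$ be as in Construction \ref{embedding} with $\dim W=5$, and let $z\in\cB_W$ be an $E$-point. Then $[z,1]=\iota_{1*}(o_{[z,1]})$ in $\CH_0(X_K)$.
\end{proposition}
\begin{proof}
Let $U$ and $J$ be attached to $z$ as in Section \ref{sec:fourfolds}. Let $V_0\subset V$ be the orthogonal complement of the plane defined by $z$, and set $H=\SO(V_0)$. Then $H$ fixes $z$ and contains $J$. Given a functional $\lambda$ on $\CH_0(X_K)$, consider the smooth function
\[ f(h)=\lambda([z,h]),\qquad h\in H(F)\backslash H(\A_f), \]
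and let $\Pi$ be the span of its right translates. Fix a finite place $v$ split in $E$. We shall show that $\SL_4(F_v)\subset J(F_v)$ acts trivially on $\Pi$.

Apply Theorem \ref{fourfold} to the functionals $\lambda\circ\iota_{g*}$ for $g\in H(\A_f)$. Since $o_{[z,u]}$ depends only on $\det u$, we find that for every $f'\in\Pi$,
\begin{equation}\label{splitting}
f'|_{J(\A_f)}=f'_0+f'_1,
\end{equation}
where $f'_0$ factors through the determinant and $f'_1$ generates a sum of minimal representations of $J(F_v)$.

Recall that a smooth representation of a $p$-adic vector group is the space of compactly supported sections of a sheaf on the dual group, whose stalks are the twisted Jacquet modules. Consider $N_2\subset J(F_v)$, and let $e\in C_c^\infty(N_2)$ be any function whose Fourier transform is supported on the non-degenerate characters. By \eqref{splitting} and Lemma \ref{jacquet} \emph{ii)}, we have $(ef')(1)=0$ for all $f'\in\Pi$. As $e$ commutes with $H(\A_f^v)$, it follows that $ef'$ vanishes on $H(F)H(\A_f^v)$. This set is dense in $H(\A_f)$ by weak approximation, so $e$ kills $\Pi$. In other words, no non-degenerate character of $N_2$ lies in the support of $\Pi$.

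We now use the larger group $H(F_v)$. The subspace $U\oplus\overline U$ gives a split subspace $L\oplus L^\vee$ of $V_0\otimes F_v$, with $J(F_v)=\GL(L)$. Write $L=L_1\oplus L_2$ so that $N_2=L_1\otimes L_2^\vee$. The subspace $L'=L_1\oplus L_2^\vee$ is totally isotropic, and $N_2$ is contained in the vector subgroup $N'=\bigwedge^2L'$ of $H(F_v)$. Characters of $N'$ correspond to alternating forms $\beta$ on $L'$. The restriction of $\beta$ to $N_2$ is non-degenerate exactly when $\beta$ pairs $L_1$ perfectly with $L_2^\vee$.

The support of $\Pi|_{N'}$ is stable under $\GL(L')\subset H(F_v)$. Every $\beta\ne0$ pairs some two complementary planes of $L'$ perfectly. Indeed, if $\beta$ has rank four take complementary Lagrangians, and if it has rank two take complementary planes which are both transverse to its kernel. So the support is contained in $\{0\}$ and $N'$ acts trivially on $\Pi$. The same is then true of the normal closure $\SL_4(F_v)$ of $N_2$ in $J(F_v)$.

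Therefore the function $u\mapsto\lambda([z,u]-\iota_{1*}o_{[z,u]})$ is fixed by $\SL_4(F_v)$. By Theorem \ref{fourfold} it lies in a sum of infinite dimensional irreducible representations of $\GL_4(F_v)$, so it is zero. Evaluating at $u=1$ and varying $\lambda$ gives the result.
\end{proof}

\section{Comparison of CM points}\label{sec:final}

In this section, we assume that $N\ge11$ and complete the proof of Theorem \ref{intromain}. The variety $X$ has a finite cover which is the component of some $X_K$ containing the points $[z,1]$ with $z\in\cD^+$. So relations between these points in $\CH_0(X_K)$ push forward to $X$. We first compare points with the same CM field.

\begin{lemma}\label{samefield}
Let $E\subset\CC$ be a CM quadratic extension of $\tau(F)$. The $E$-points are dense in $\cD^+$, and they all have the same class $o_E\in\CH_0(X)$.
\end{lemma}
\begin{proof}
Over the totally imaginary field $E$, every quadratic form in five variables is isotropic. As $\dim V\ge13$, the space $V\otimes_FE$ has Witt index at least $5$. So any two $E$-points $z,z'\in\cD^+$ with $(z,z')=0$ lie in a totally isotropic subspace $W$ of dimension $5$. Since $\cB_W$ is connected, Proposition \ref{dies} shows that they have the same class.

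Now let $z_0\in\cD^+$ be arbitrary. Choose a hyperbolic pair $e,e'\in V\otimes_FE$ with $(e,z_0)\ne0$, and let $V'$ be its orthogonal complement. The map
\[ y\mapsto e'+y-\tfrac12(y,y)e,\qquad y\in V'\otimes_E\CC, \]
is a chart around $z_0$ of the quadric containing $\cD$, and it is defined over $E$. The images of $y$ and $y'$ are orthogonal exactly when $y-y'$ is isotropic. Take coordinates with respect to a basis of $V'$ consisting of isotropic vectors, and choose a polydisc around $z_0$ contained in $\cD^+$. Its $E$-points are dense in it. Any two of them can be joined inside the polydisc by changing one coordinate at a time, so they have the same class. Overlapping polydiscs share an $E$-point and $\cD^+$ is connected, so the lemma follows.
\end{proof}

To compare different fields, we use the usual description of the Hodge class of a Shimura curve by Hecke operators (cf.\ \cite{Zha01}). For a subspace $V_1\subseteq V$ of signature $(k,2)$ at $\tau$, write $\cD_{V_1}^+=\cD^+\cap\PP(V_1\otimes_{F,\tau}\CC)$. Its image in $X$ is a \emph{special cycle} of dimension $k$.

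\begin{lemma}\label{curve}
Suppose that $\dim V_1=3$ and that $\cD^+_{V_1}$ contains both an $E$-point and an $E'$-point. Then $o_E=o_{E'}$.
\end{lemma}
\begin{proof}
Let $\Gamma_1=\Gamma\cap\SO(V_1)(F)$ and let $C$ be the compact curve $\Gamma_1\backslash\cD_{V_1}^+$. Choose $\gamma\in\SO(V_1)(F)$ acting on $\cD_{V_1}^+$ as an elliptic element of infinite order. Then $\Gamma_1$ and $\gamma$ generate a dense group of automorphisms of the disc. Let $t$ be the Hecke correspondence defined by $\gamma$ and let $d$ be its degree, so that $t\ell=d\ell$ up to torsion.

Suppose that a holomorphic $1$-form $\alpha$ on $C$ satisfies $t\alpha=d\alpha$. The form $t\alpha$ is a sum of $d$ translates of $\alpha$, all with the same norm on a common cover, so they all equal $\alpha$. Thus $\alpha$ is invariant under a dense group and is zero. It follows that the characteristic polynomial $p$ of $t$ on $H^1(C)$ has $p(d)\ne0$.

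The correspondence $p(t)$ kills the Jacobian of $C$. So for every point $y\in C$, we have
\[ p(t)\,y=p(d)\,\ell/\deg\ell\quad\text{in }\CH_0(C). \]
If $y$ is an $E$-point, then the left hand side is supported on $E$-points and has degree $p(d)$. Hence $\ell/\deg\ell$ pushes forward to $o_E$. By symmetry, it also pushes forward to $o_{E'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intromain}]
Given $E$ and $E'$, let $P\subset V$ be the plane of an $E$-point and let $x,y$ be a basis of $P$. By density, there is an $E'$-point whose plane $P'$ contains a vector $y'$ so close to $y$ at $\tau$ that $P''=Fx+Fy'$ is a negative plane at $\tau$. This plane defines an $E''$-point of $\cD^+$ for some $E''$. The spaces $P+P''$ and $P''+P'$ have dimension at most three, so Lemma \ref{curve} gives $o_E=o_{E''}=o_{E'}$. Together with Lemma \ref{samefield}, this shows that all small CM points have the same class $o_X$ with complex coefficients.

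The generating series of special divisors on an orthogonal Shimura variety over $F$ is modular \cite[Thm.\ 1.3]{YZZ09}. As in Lemma \ref{hodgeclass}, it follows that on such a variety $\ell$ is a linear combination of special divisors. By induction on $k$, for each special cycle $Y\subseteq X$ of dimension $k$ the class $\ell^k\cdot[Y]$ is a linear combination of small CM points. Therefore
\begin{equation}\label{top}
\ell^k\cdot[Y]=\deg(\ell^k\cdot[Y])\,o_X.
\end{equation}
This includes the case $Y=X$.

Finally, $X$ has trivial Albanese variety, so its integral Chow group of $0$-cycles is torsion free by Rojtman's theorem \cite{Roj80}. All of the above equalities thus hold with integral coefficients.
\end{proof}

\begin{corollary}\label{ring}
Suppose that $N\ge11$. The subring of $\CH^*(X)_\Q$ generated by $\ell$ and the special cycles is equal to $\Q\,o_X$ in codimension $N$.
\end{corollary}
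\begin{proof}
By the excess intersection formula for special cycles \cite{YZZ09,Kud21}, this subring is spanned by the classes $\ell^j\cdot[Y]$ with $Y$ special. Now apply \eqref{top}.
\end{proof}

\begin{remark}
The small CM points are defined over $\overline\Q$, and $\CH_0(X_{\overline\Q})\to\CH_0(X_\CC)$ is injective. So the rational equivalences of Theorem \ref{intromain} hold over $\overline\Q$, as the conjecture requires.
\end{remark}

\end{document}
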